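\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assumption}{Assumption}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\cS{\mathcal S}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\Lip{\textup{\textsc{Lip}}(\kappa,\delta)}
\newcommand\ExpFat{\textup{\textsc{Exp-Fat}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[The Ising model on degenerate $s$-embeddings]{The planar Ising model on $s$-embeddings without non-degeneracy assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

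\begin{abstract}
We study the Ising model on $s$-embeddings assuming only that the origami map is $\kappa$-Lipschitz, $\kappa<1$, above a scale $\delta$. We show that $s$-holomorphic functions never exhibit the exponential blow-up allowed by the existing regularity theory. This removes the assumption \ExpFat\ from Mahfouf's theorems on full-plane fermions, energy correlations and crossing probabilities. Under the same single assumption we prove the convergence of the FK observable, of fermions and of energy correlations in arbitrary simply connected domains, for an arbitrary $\kappa$-Lipschitz limit of the origami maps.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General context}
How regular must a weighted planar graph be for its Ising model to have a scaling limit? The discrete holomorphic methods of \cite{Smi,CS,HS} were developed on the square lattice and on isoradial graphs with angles bounded from below. Chelkak's $s$-embeddings \cite{Che20} extend them to general weights. In that framework (near-)critical behaviour is expected to follow from a single large-scale condition, $\Lip$. The available theorems require more.

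In the full plane, Mahfouf \cite{Mah25} identified the limit of Kadanoff--Ceva fermions with a kernel of a conjugate Beltrami equation. Besides $\Lip$ he assumes \ExpFat, which forbids macroscopic clusters of faces that are exponentially thin in $\delta^{-1}$. His crossing estimates \cite{Mah23} use a quantitative form of the same assumption. Chelkak and Wei \cite{CW}, who prove strong crossing estimates under bounded geometry, note that it is unknown whether \ExpFat\ is needed there.

In rough bounded domains, the FK observable is known to converge under bounded geometry when the origami map is $O(\delta)$-close to a constant \cite{Che20} or to a smooth function \cite{Par}. Energy correlations are treated in \cite{Mah25} for $C^1$ domains and $C^2$ origami limits, and the case of Lipschitz limits is left open. We remove all these additional hypotheses.

\subsection{Definition of an $s$-embedding and its scale}
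An $s$-embedding $\cS$ is a locally finite tiling of $\C$ by non-degenerate tangential quadrilaterals, called quads, with bipartite vertex set $\Lambda=G^\bullet\cup G^\circ$. Spins live on $G^\circ$. The two spins of a quad $z$ interact with weight $e^{-2\beta J_z}=\tan\frac12\theta_z$, where $\theta_z\in(0,\frac\pi2)$ is determined by the shape of $z$ \cite[(2.8)]{Che20}. Their product is denoted $\varepsilon_z$. We write $r_z$ for the inradius of $z$ and identify $z$ with its incentre.

Edges $c=(v^\bullet v^\circ)$ are called corners. Define $x_c\in\C$, up to sign, by $x_c^2=v^\bullet-v^\circ$, and put $\delta_c=|x_c|^2$. The origami map is defined by $\cQ(v^\bullet)-\cQ(v^\circ)=\delta_c$. Let $\cT$ be the triangulation obtained by joining each incentre to the four vertices of its quad. Then $\cQ$ extends to a $1$-Lipschitz function on $\C$, with gradient $x_c^2/\delta_c$ on both triangles adjacent to $c$.

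\begin{assumption}[$\Lip$]
We have $\kappa<1$, and $|\cQ(v)-\cQ(v')|\le\kappa|v-v'|$ for all $v,v'\in\Lambda$ with $|v-v'|\ge\delta$.
\end{assumption}

This is assumed throughout. Unless stated otherwise, the positive constants $C,\beta$ depend only on $\kappa$. Quads have diameter less than $2\delta$, so $|\cQ(y)-\cQ(y')|\le\kappa|y-y'|+C\delta$ on $\C$. For a sequence $\cS^\delta$ with $\delta\to0$ we assume, after extraction, that $\cQ^\delta$ converges locally uniformly to a $\kappa$-Lipschitz function $\vartheta$. For example, every rhombic tiling with side $\delta/2$ satisfies $\textsc{Lip}(\frac12,\delta)$ and gives $\vartheta=0$. If each rhombus has an angle $\exp(-\delta^{-2})$, then \ExpFat\ fails.

\subsection{$S$-holomorphic functions and their primitives}
We identify $\C$ with $\R^2$ and write $p\cdot q=\operatorname{Re}(\bar pq)$. A function $F$ on quads is \emph{$s$-holomorphic} if, for each corner $c$, the number $F_c:=F(z)\cdot x_c$ is the same for both quads $z$ containing $c$. (The function of \cite{Che20} is $e^{i\pi/4}\overline F$.) Constants are $s$-holomorphic. We regard $F$ as a piecewise constant function on $\C$.

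Let $M(y)$ be the symmetric real $2\times2$ matrix given by $M(y)p=\frac12(y\bar p+\cQ(y)p)$. Its increment along $c$ is $x_cx_c^{\top}$. Hence
\[
I[F]=\int dM\,F,\qquad H[F,G]=\int F\cdot dM\,G,\qquad H[F]=H[F,F]
\]
are locally well defined up to constants. They are continuous, and affine on the triangles of $\cT$.

Now replace $\cQ$ by $\vartheta$ in $M$. A continuous function $f$ is called \emph{$\vartheta$-holomorphic} if the form $dM\,f$ is closed. We use the same notation $I[f]$, $H[f,g]$.

\section{Main results}

\subsection{Results in the full plane}
For $a,\rho\in\C$, let $K_\vartheta(\cdot,a)\rho$ be the unique $\vartheta$-holomorphic function $k$ on $\C\setminus\{a\}$ with $k(y)=O(|y-a|^{-1})$ and $\oint dM\,k=\rho$ around $a$ (Proposition~\ref{prop:limit}). Thus $K_\vartheta(y,a)$ is a real $2\times 2$ matrix. It is the kernel of \cite{Mah25} in another normalization, and $\overline{K_0(y,a)\rho}=\rho/(\pi i(y-a))$.

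\begin{theorem}\label{thm:plane}
Assume only $\Lip$. Let corners $c_1,c_2$ and quads $z_1,z_2$ of $\cS^\delta$ approximate points $a_1\ne a_2$. The infinite-volume correlations satisfy
\begin{align}
\frac{\langle\chi_{c_1}\chi_{c_2}\rangle_{\cS^\delta}}{(\delta_{c_1}\delta_{c_2})^{1/2}}
&=2\,\frac{x_{c_1}}{|x_{c_1}|}\cdot K_\vartheta(a_1,a_2)\frac{x_{c_2}}{|x_{c_2}|}+o(1),\label{eq:ferm}\\
\frac{\cos\theta_{z_1}\cos\theta_{z_2}}{r_{z_1}r_{z_2}}\Cov_{\cS^\delta}(\varepsilon_{z_1},\varepsilon_{z_2})
&=4\,|\det K_\vartheta(a_1,a_2)|+o(1).\label{eq:cov}
\end{align}
The errors are uniform on compact subsets of $\{a_1\ne a_2\}$, however degenerate these corners and quads are.
\end{theorem}

Multi-point correlations follow by the Pfaffian formula. In modulus, the prefactor in \eqref{eq:ferm} is twice the one printed in \cite{Mah25}. The value given here is the one consistent with the square lattice \cite{HS}.

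The main analytic input is the next theorem. In \cite{CLR,Che20}, such bounds appear as one branch of an alternative. The other branch is growth of order $\exp(C^{-1}r/\delta)$, and \ExpFat\ is used to exclude it.

\begin{theorem}\label{thm:reg}
If $F$ is $s$-holomorphic in $B(y,r)$ and $r\ge C\delta$, then
\[
|F(y)|\le Cr^{-1}\osc_{B(y,r)}I[F],\qquad |F(y)|^2\le Cr^{-1}\osc_{B(y,r)}H[F].
\]
\end{theorem}

We also answer the question raised in the remark following \cite[Theorem~1.1]{CW}.

\begin{theorem}\label{thm:rsw}
Consider the FK-Ising model with free boundary conditions in an annulus with radii $r$ and $2r$, where $r\ge C\delta$. With probability at least $C^{-1}$, an open circuit surrounds the inner disc. The same holds for the dual model.
\end{theorem}

\subsection{Results in bounded domains}
Let $\Omega$ be any bounded simply connected domain. Let discrete domains $\Omega^\delta$ on $\cS^\delta$ (Section~\ref{sub:KC}) converge to $\Omega$ in the Carath\'eodory sense. Boundary arcs are understood as arcs of prime ends.

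\begin{theorem}\label{thm:FK}
Let $J$ be a non-trivial boundary arc of $\Omega$. Up to sign, there is a unique $\vartheta$-holomorphic function $f_J$ on $\Omega$ with a primitive $h_J=H[f_J]$ that takes values in $[0,1]$, tends to $1$ on the interior of $J$, and tends to $0$ off the closure of $J$. The FK observables of $\Omega^\delta$ with free arcs $J^\delta\to J$ converge, up to sign, to $f_J$ locally uniformly.
\end{theorem}

\begin{theorem}\label{thm:wired}
There is a kernel $K_{\Omega,\vartheta}$, depending only on $\Omega$ and $\vartheta$, such that \eqref{eq:ferm} and \eqref{eq:cov} hold for the wired model in $\Omega^\delta$ with $K_{\Omega,\vartheta}$ in place of $K_\vartheta$. The difference $R=K_{\Omega,\vartheta}-K_\vartheta$ is continuous on $\Omega\times\Omega$. If $z$ approximates $a\in\Omega$, then, with $\|\cdot\|$ the operator norm,
\begin{equation}\label{eq:density}
\frac{\cos\theta_z}{r_z}\big(\E_{\Omega^\delta}[\varepsilon_z]-\E_{\cS^\delta}[\varepsilon_z]\big)\longrightarrow 2\|R(a,a)\|.
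\end{equation}
\end{theorem}

The limits do not depend on the lattices. So whenever $\cQ^\delta\to0$, at any speed, they are those of the square lattice: $h_J$ is harmonic measure, and the limit in \eqref{eq:density} is $\pi^{-1}$ times the hyperbolic metric element of \cite{HS}. This covers isoradial graphs with no condition on the angles.

\subsection{Novelties, related works and open questions}
The first bound of Theorem~\ref{thm:reg} is an argument principle. It is close in spirit to the Rad\'o--Kneser--Choquet theorem and to the proof of Tutte's theorem by counting sign changes \cite{GGT}. The second bound comes from comparing $F$ with a function that has a pole. At the boundary, we prove a Beurling estimate directly for $H[F]$, using no discrete Laplacian and no crossing estimates.

Several ideas are borrowed. Viewing a primitive of the fermion as a Green function is due to Mahfouf \cite{Mah25}. He bounds this function by a result of Basok, which we replace by an energy argument. Testing wired boundary conditions against FK observables also appears in \cite{Mah25}, following Wan's thesis. The comparison principle is \cite[Proposition~2.11]{Che20}, and Proposition~\ref{prop:apriori} uses the usual renormalization dichotomy.

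We do not treat spin correlations, rates of convergence, or the strong crossing estimates of \cite{CW}.

\section{Notations and basic tools}

\subsection{Sign changes and maximum principles}
Let two corners $c,c'$ of a quad $z$ meet at a vertex $v$. We always choose the signs of $x_c,x_{c'}$ so that their arguments differ by the half-angle $\phi_{v,z}\in(0,\pi)$ of $z$ at $v$. We say that $F$ \emph{changes sign at} $(v,z)$ if $F_cF_{c'}<0$. Half-angles sum to $\pi$ around a quad and around a vertex. So, if no $F_c$ vanishes, $F$ changes sign once in each quad, and an odd number $N_F(v)$ of times around each vertex.

For $H=H[F,G]$ we have (see \cite[Section~2]{Che20})
\begin{gather}
H(v^\bullet)-H(v^\circ)=F_cG_c,\qquad H(v)-H(z)=\tfrac12\omega_v(F_cG_{c'}+F_{c'}G_c),\label{eq:incr}\\
H(z)=\tfrac12\sin^2\theta_z\,\big(H(v_0^\bullet)+H(v_1^\bullet)\big)+\tfrac12\cos^2\theta_z\,\big(H(v_0^\circ)+H(v_1^\circ)\big),\label{eq:centre}
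\end{gather}
where $\omega_{v^\bullet}=\cos\theta_z$ and $\omega_{v^\circ}=-\sin\theta_z$. Formula \eqref{eq:centre} follows from \eqref{eq:incr} and polarization. Indeed, by the propagation equation, the four values $F_c$ are proportional to $\cos(t+\theta_z)$, $\cos t$, $\sin(t+\theta_z)$, $\sin t$ for some $t$.

\begin{lemma}\label{lem:sign}
\textup{(i)} Let $F$ change sign at $(v,z)$. Then $H[F,G](v)$ is a convex combination, with positive weights, of the values at $z$ and at the two vertices of $z$ adjacent to $v$. It is also such a combination of the values at the three other vertices of $z$.

\textup{(ii)} Let $U$ be $s$-holomorphic around $v$ and vanish on some, but not all, of the quads containing $v$. Then $N_{U+p}(v)\ge3$ for an open set of constants $p$ accumulating at $0$.
\end{lemma}
\begin{proof}
For (i), use \eqref{eq:incr}, \eqref{eq:centre} and
\[
(F_cG_{c'}+F_{c'}G_c)+|F_{c'}/F_c|\,F_cG_c+|F_c/F_{c'}|\,F_{c'}G_{c'}=0.
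\]
For (ii), take a corner $c$ at $v$ with $U_c\neq0$, and the corners $c',c''$ at $v$ of a quad where $U=0$. As $x_{c'},x_{c''}$ are independent, a small $p$ can make the signs of $U+p$ alternate along $c,c',c''$. This gives two sign changes, hence three.
\end{proof}

A \emph{discrete domain} is a bounded simply connected open set whose boundary consists of corners. Boundary vertices and corners are counted as prime ends, so slits are allowed. The corners of the domain at a boundary vertex form a fan. We say that $F$ is \emph{wired} at a boundary vertex $v^\bullet$, or \emph{free} at a boundary vertex $v^\circ$, if its values at the two ends of the fan are opposite. If $F,G$ are both wired (both free) along an arc, then $H[F,G]$ is constant on its white (black) vertices.

\begin{lemma}\label{lem:comp}
Let $\Psi=H[F]-H[Z]$, with $F_c^2\ne Z_c^2$ for all $c$. A vertex around which $F,Z$ are $s$-holomorphic has both a strictly higher and a strictly lower neighbour in $\cT$. A boundary vertex at which $F$ is wired (free) has a strictly higher (lower) neighbour.
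\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sign}(i) to $\Psi=H[F-Z,F+Z]$. At a wired vertex, if $F_c^2<Z_c^2$ for some corner of the fan, then the other end of $c$ is higher. Otherwise $F-Z$ has the signs of $F$, so it changes sign in the fan. The free case is symmetric.
\end{proof}

Adding a small generic constant to $Z$ gives weak maximum principles without the condition $F_c^2\neq Z_c^2$. They apply in particular to $H[F]$, to $H[F,G]$, and to the components of $I[F]$.

\subsection{Kadanoff--Ceva observables}\label{sub:KC}
We say that $F$ has a \emph{pole} at a quad $w$ if it is $s$-holomorphic on the other quads. Its residue is $\Res F=\oint_{\partial w}dI[F]$. It vanishes exactly when $F$ extends $s$-holomorphically to $w$. If $G$ is regular at $w$, then the period of $H[F,G]$ around $w$ is $G(w)\cdot\Res F$.

We recall standard facts from \cite{CCK} and \cite[Section~2]{Che20}. Consider a discrete domain $\Omega$ whose boundary spins are identified, and a corner $c_0$ of an inner quad $w$. The correlations $\langle\chi_c\chi_{c_0}\rangle_\Omega$ are the corner values of a function with a pole at $w$, wired along $\partial\Omega$. They take the values $\pm1$ on the two sides of $c_0$, so the residue is $\pm2x_{c_0}$. We fix the sign convention for which it is $2x_{c_0}$.

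By Lemma~\ref{lem:comp}, a wired function without a pole vanishes. Hence there is a unique wired function $K_\Omega(\cdot,w)\rho$ with a pole of residue $\rho$ at $w$, and
\begin{equation}\label{eq:KC}
\langle\chi_c\chi_{c_0}\rangle_\Omega=2\,x_c\cdot K_\Omega(z,w)x_{c_0}\qquad(c\in z\ne w).
\end{equation}
The primitive $H[K_\Omega(\cdot,w)\rho]$ is single-valued. We normalize it to vanish at white boundary vertices.

Next, split $\partial\Omega$ at two marked corners into a wired arc $W$ and a free arc $J$. The \emph{FK observable} $Y_c=\E[\chi_c\mu_J\sigma_W]$ is $s$-holomorphic, wired along $W$, free along $J$, and equals $\pm1$ at the marked corners. One has $0\le H[Y]\le1$. Moreover $H[Y]=0$ at the white vertices of $W$ and $H[Y]=1$ at the black vertices of $J$. We call these vertices \emph{frozen}. At a corner with a frozen endpoint, $Y_c$ is a pure spin or disorder correlation, so it is non-zero.

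\begin{lemma}\label{lem:FK}
\textup{(i)} $Y$ does not change sign at a frozen vertex.

\textup{(ii)} If $F$ is $s$-holomorphic in $\Omega$, then $H[F,Y]$ attains its extrema at frozen vertices. Suppose instead that $F$ has a pole at $w$, with $Y(w)\ne0$ and $Y(w)\cdot\Res F=0$. Then, outside a disc around $w$, the extrema are attained at frozen vertices or on the boundary of the disc.
\end{lemma}
\begin{proof}
Part (i) follows from Lemma~\ref{lem:sign}(i) and $0\le H[Y]\le1$. For (ii), add a small generic constant to $Y$. It then changes sign at every vertex that is not frozen. In the presence of a pole, perturb the residue of $F$ to keep $H[F,Y]$ single-valued. Finally add a small multiple of $Y$ to $F$, so that no $F_c$ vanishes, and apply Lemma~\ref{lem:sign}(i).
\end{proof}

\subsection{Two known estimates}
We use two results of Chelkak, Laslier and Russkikh \cite[Section~6]{CLR}. Both need only $\Lip$.

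\smallskip\noindent
\textbf{H\"older estimate} \cite[Proposition~6.13]{CLR}. If $F$ is $s$-holomorphic in $B(y,R)$ and $C\delta\le r\le R$, then $\osc_{B(y,r)}F\le C(r/R)^\beta\osc_{B(y,R)}F$.

\smallskip\noindent
\textbf{Uniform crossing.} Consider the martingale random walk on an S-graph $\cS+p^2\cQ$, $|p|=1$, and let $r\ge C\delta$. Started in $B(y-2r,r/2)$, the walk hits $B(y+2r,r/2)$ before leaving $y+[-3r,3r]\times[-r,r]$ with probability at least $C^{-1}$. The same holds for rotated rectangles.

\smallskip
By the first estimate, locally bounded $s$-holomorphic functions on $\cS^\delta$ have locally uniform subsequential limits. Since $dM^\delta\to dM$ weakly-$*$ in $L^\infty$, these limits are $\vartheta$-holomorphic, and the primitives $I$ and $H$ converge too.

\subsection{The limiting equation}
For quasiregular maps we refer to \cite{AIM}.

\begin{lemma}\label{lem:qr}
Let $f,g$ be $\vartheta$-holomorphic on a connected open set. Then $I[f]$ and $\bar f$ are quasiregular, with distortion depending only on $\kappa$. In particular, the zeros of $f$ are isolated unless $f\equiv0$. If $f,g\not\equiv0$, then $H[f,g]$ has no local extremum.
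\end{lemma}
\begin{proof}
Put $\psi=\bar f$ and $k=\kappa/(2-\kappa)$. From $2\,dI=\psi\,dy+\bar\psi\,d\vartheta$ and $|\vartheta_y|\le\kappa/2$ we get $|I_{\bar y}|\le k|I_y|$. Thus $I$ solves a real-linear Beltrami equation. Equivalently, $\operatorname{Re}I$ solves a uniformly elliptic divergence-form equation, whose coefficients depend continuously on $\nabla\vartheta$, and $\operatorname{Im}I$ is its conjugate \cite[Theorem~16.1.6]{AIM}.

Mollify $\vartheta$ and solve the corresponding Dirichlet problem in a disc with data $\operatorname{Re}I$. Since $\nabla\vartheta_\epsilon\to\nabla\vartheta$ almost everywhere, we obtain smooth $\vartheta_\epsilon$-holomorphic functions converging to $f$ in $L^2$. For smooth functions, closedness reads $\psi_{\bar y}=(\bar\psi)_y\vartheta_{\bar y}-(\bar\psi)_{\bar y}\vartheta_y$, whence $|\psi_{\bar y}|\le k|\psi_y|$. By Caccioppoli's inequality this passes to the limit.

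The derivative of $H[f,g]$ along the vector field $fg$ (complex product) is at least $\frac12(1-\kappa)|fg|^2$. So a local extremum is an isolated zero of $fg$, and it is strict. The field $fg$ is then transversal to a closed level curve of a mollification of $H[f,g]$ around this point, so it has index $1$. This is impossible, since $\bar f$ and $\bar g$ preserve orientation.
\end{proof}

\section{The full-plane kernel}

\subsection{An argument principle}
\begin{proof}[Proof of the first bound in Theorem~\ref{thm:reg}]
Shrinking $r$, we may work in the closed disc. Let $p=F(y)$ and $U=F-p$. Suppose that $r|p|>A\osc I[F]$, with $A=A(\kappa)$ large. For $y'\in B(y,r/2)$ and $y''\in\partial B(y,r)$,
\[
I[U](y'')-I[U](y')=-\tfrac12(y''-y')\bar p-\tfrac12\big(\cQ(y'')-\cQ(y')\big)p+O(\osc I[F]).
\]
The first term dominates the sum of the others. So the image of the circle winds exactly once around $I[U](y')$. This persists when a small generic constant is added to $U$.

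After this perturbation, the Jacobian of $I[U]$ on a triangle adjacent to $c$ is $U_c^2/(2\delta_c)>0$. Along $c$, the increment of $I[U]$ is $U_cx_c$. So the angle of a quad $z$ at $v$ is mapped to an angle $\phi_{v,z}+\pi$ if $U$ changes sign at $(v,z)$, and to an angle $\phi_{v,z}$ otherwise. The local degree at $v$ is therefore $\frac12(1+N_U(v))$. All local degrees are positive, so $N_U(v)=1$ in $B(y,r/2)$.

The unperturbed $U$ vanishes on a quad containing $y$. By Lemma~\ref{lem:sign}(ii), it vanishes on all of $B(y,r/4)$. Then $\osc I[F]\ge C^{-1}r|p|$, a contradiction.
\end{proof}

Combining this bound with the maximum principle for $I[F]$, we get, for $r\ge C\delta$ and $F$ $s$-holomorphic in $B(y,3r/2)$,
\begin{equation}\label{eq:max}
\sup\nolimits_{B(y,r)}|F|\le C\sup\nolimits_{B(y,3r/2)\setminus B(y,r)}|F|.
\end{equation}

\subsection{A random walk}
Fix a unit vector $p$ with all $p_c\neq0$, and put $q=ip$. Around a vertex, $x_c$ turns monotonically by $\pi$. So each vertex $v$ lies in exactly one quad $z(v)$ at which $p$ changes sign, and $v\mapsto z(v)$ is a bijection. For $u:\Lambda\to\R$, set
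\[
Lu(v)=\oint_{\partial z(v)}\frac{q_c}{p_c}\,du=\sum_{v'\in z(v),\,v'\ne v}\lambda(v,v')\big(u(v')-u(v)\big).
\]
The $\lambda(v,v')$ are positive, because $q_c/p_c=\tan(\arg x_c-\arg p)$ decreases along $\partial z(v)$ except at $v$. Put $\Gamma(u)=L(u^2)-2uLu$. We have:
\begin{enumerate}
\item[(a)] $\sum_vLu(v)=0$ if $u$ has finite support, since each corner appears twice.
\item[(b)] $Lu(v)=0$ if and only if $u=H[F,p]$ on $z(v)$ for some value $F(z(v))$. Indeed, such functions lie in the kernel and form a space of dimension three.
\item[(c)] In that case, $\Gamma(u)(v)=2\oint H[F,p]\,dH[F,q]=2\Area I[F](z(v))$.
\end{enumerate}

Let $T=Mp$ and $m=\Gamma(\operatorname{Re}T)+\Gamma(\operatorname{Im}T)$. Let $V_t$ be the walk with rates $\lambda(v,v')/m(v)$. By (a), the measure $m$ is invariant. By (b), $T(V_t)$ and $|T(V_t)|^2-t$ are martingales. The map $T$ is bi-Lipschitz above scale $C\delta$. By (c) and a degree argument, $m(B(y,r))\ge C^{-1}r^2$ for $r\ge C\delta$.

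Up to a similarity, $T$ is the S-graph $\cS+p^2\cQ$. Started at $v$, the S-graph walk stays in the image of $z(v)$ until it hits one of the three other vertices. Being a martingale, it hits them with their barycentric probabilities. So the jump chain of $V$ is a trace of the S-graph walk, and uniform crossing holds for $V$. Note also that $V$ moves on a planar graph, since it uses one diagonal of each quad.

\begin{lemma}\label{lem:loop}
Let $r\ge C\delta$ and $u:\Lambda\to\R$. Some trajectory of $V$ makes a loop around $B(y,r)$ inside $B(y,2r)$, then leaves $B=B(y,16r)$, and satisfies
\[
\osc u\le C\Big(\sum\nolimits_B\Gamma(u)\Big)^{1/2}+C\sum\nolimits_B|Lu|.
\]
\end{lemma}
\begin{proof}
Start $V$ from the normalized restriction of $m$ to $B(y,r)$, and stop it when it leaves $B$. By uniform crossing it makes such a loop with probability at least $C^{-1}$. The expected exit time is $O(r^2)$. So, with probability bounded from below, both the loop and the exit occur before a time $t_0=Cr^2$.

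At all times, the law of the walk on $B$ is dominated by $Cr^{-2}m$. Up to time $t_0$, the drift of $u(V_t)$ thus has expected total variation at most $C\sum_B|Lu|$. Its martingale part has variance at most $C\sum_B\Gamma(u)$. Conclude by the inequalities of Doob and Markov.
\end{proof}

\subsection{Construction and convergence of the kernel}
\begin{proposition}\label{prop:kernel}
There are matrices $K(z,w)=-K(w,z)^\top$, $z\ne w$, such that $K(\cdot,w)\rho$ has a pole of residue $\rho$ at $w$, and $\|K(z,w)\|\le C/|z-w|$ whenever $|z-w|\ge C\delta$.
\end{proposition}
\begin{proof}
Choose $p$ such that $p$ and $q$ are both generic. Let $w=z(v_0)$ and $R\ge C\delta$. Let $g\ge0$ solve $Lg=-\mathbf 1_{v_0}$ in $B=B(w,R)$, with $g=0$ outside $B$. By (b), $g=H[F,p]$ in $B(w,R-2\delta)$, where $F$ has a pole at $w$ with residue $-q$.

Put $u=\min(g,t)$. Then $Lu\le0$ in $B$, and $0\le Lu\le Lg$ outside $B$. By (a),
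\[
\sum\nolimits_B|Lu|\le1,\qquad\sum\Gamma(u)=-2\sum uLu\le2t.
\]
Apply Lemma~\ref{lem:loop} with $r=R/16$. The trajectory ends where $u=0$, so $u\le C(\sqrt t+1)$ on a loop around $w$ in $B(w,R/8)$. Fix $t=t(\kappa)$ such that this bound is less than $t$. By the maximum principle, $g=u<t$ outside the loop.

Let $R/4\le|y-w|\le3R/4$. By (c), the images under $I[F]$ of the quads in $B(y,R/10)$ have total area at most $t$. The conjugate function $H[F,q]$ is harmonic there for the walk associated with $q$, and (c) bounds the sum of its $\Gamma$ by $2t$. Lemma~\ref{lem:loop} and the maximum principle give $\osc H[F,q]\le C$ on $B(y,R/200)$. Hence $\osc I[F]\le C$ on this disc, and $|F(y)|\le C/R$ by the first bound in Theorem~\ref{thm:reg}.

Repeat this with $q$ in place of $p$ and take linear combinations. We obtain functions $F_R$ with residue $\rho$ such that $|F_R|\le C|\rho|/R$ on this annulus. The difference $F_{2R}-F_R$ has no pole. By \eqref{eq:max}, it is at most $C|\rho|/R$ in $B(w,R/2)$. So $F_R$ converges along dyadic $R$ to a function $K(\cdot,w)\rho$ with the stated bound.

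Finally, the period of $H[K(\cdot,w)\rho,K(\cdot,z)\rho']$ along large circles vanishes. This is the antisymmetry.
\end{proof}

\begin{proposition}\label{prop:limit}
The kernel $K_\vartheta$ exists and is unique, and $K^\delta\to K_\vartheta$ locally uniformly off the diagonal. Moreover, if $|\rho|=1$, then
\begin{equation}\label{eq:log}
H[K_\vartheta(\cdot,a)\rho,\,i\rho]=-\tfrac1{2\pi}\log|\zeta|+\mathrm{const},
\end{equation}
where $\zeta$ is a $C$-quasiconformal homeomorphism of $\C$ with $\zeta(a)=0$.
\end{proposition}
\begin{proof}
Let $w^\delta\to a$. Every subsequential limit $k$ of $K^\delta(\cdot,w^\delta)\rho$ has the defining properties of $K_\vartheta(\cdot,a)\rho$. For any $k$ with these properties, Sto\"ilow factorization shows that $I[k]$ is a multivalued holomorphic function of some $\zeta$ as above.

A single-valued component of $I[k]$ is then harmonic in $\zeta$. It grows at most logarithmically at $0$ and $\infty$, since $|\zeta(y)|$ lies between two powers of $|y-a|$. So it is an affine function of $\log|\zeta|$, with slope fixed by the period. This gives \eqref{eq:log}. For $\rho=0$ it gives $k=0$. This proves uniqueness, and therefore convergence.
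\end{proof}

\section{Regularity theory for the primitive of the square}

\subsection{The gradient estimate}
\begin{proof}[Proof of the second bound in Theorem~\ref{thm:reg}]
Suppose that the bound fails for every $C$. After rescaling, we obtain embeddings with $\delta_n\to0$ and $\cQ_n\to\vartheta$, and $s$-holomorphic functions $F_n$ on $B(0,r_n)$, $r_n\to\infty$, such that
\[
F_n(0)\to p,\qquad|p|=1,\qquad\sup|H[F_n]|\to0.
\]

\textbf{Step 1: a test function.} For small $t\ne0$, the linear form $\rho\mapsto ip\cdot K_\vartheta(0,1)\rho+t\,p\cdot\rho$ is non-zero. Its kernel is spanned by a unit vector $\rho_t=\rho_0+O(t)$. Set
\[
k_t=K_\vartheta(\cdot,1)\rho_t,\qquad f_t=k_t+t\,i\rho_t .
\]
Then $f_t(0)$ is parallel to $p$. The three terms of
\[
H[f_t]=H[k_t]+2tH[k_t,i\rho_t]+t^2H[i\rho_t]
\]
are single-valued. Normalize the first to vanish at infinity, and the others to vanish at $0$.

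Assume that $H[k_0](0)\ge0$ and take $t>0$. (Otherwise take $t<0$, reverse all inequalities and exchange the colours.) Then $H[f_t](0)\ge-O(t)$. On the circle $|y|=1/t$, \eqref{eq:log} gives $H[f_t]\le-C^{-1}t\log(1/t)+O(t)$. Fix $t$ so small that the value at $0$ exceeds the maximum on this circle, and put $D=B(0,1/t)$.

Let $w$ be a quad containing $1$. Define $Z=K^{\delta_n}(\cdot,w)\rho+t\,i\rho$, choosing $\rho\to\rho_t$ such that $Z(0)=s_nF_n(0)$ with $s_n$ real and bounded. The primitive $H[Z]$ is single-valued. Put $X=s_nF_n$ and $s=H[Z](0)$. For a fixed $\epsilon>0$ and large $n$,
\[
H[Z]<s-4\epsilon\ \text{ on }\partial D,\qquad|H[X]|<\epsilon\ \text{ on }\overline D.
\]

We may assume that $\rho$ is parallel to $x_e$ for an edge $e$ of $w$. Indeed, the four vectors $x_c$ cut the set of directions into four intervals, one for each vertex. Let $v$ be the vertex whose interval contains $\rho$. Consider the branch of hyperbola through the two neighbours of $v$, with foci $v$ and the opposite vertex. A new vertex of degree two on this branch splits $w$ into two tangential quads; this is the series or parallel law for an Ising edge. As the new vertex moves, $x_e$ for the new edge $e$ at $v$ sweeps the interval.

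The function $X$ extends to the new quads with unchanged value. Since $\Res Z$ is parallel to $x_e$, the function $Z$ extends so as to be $s$-holomorphic across every edge except $e=(e^\bullet e^\circ)$. The primitive $H[Z]$ is continuous across $e$.

\textbf{Step 2: every closed level curve of $H[Z]$, at a generic level, crosses $e$.} Suppose that one does not. Orient it with higher values on its left. By \eqref{eq:incr}, each edge that it crosses has its black end on the left. So it enters and leaves each quad through two edges $c,c'$ with a common vertex $v$.

Either the centre of the quad, or all three other vertices, lie on the opposite side of the level from $v$. In both cases Lemma~\ref{lem:sign}(i) gives $Z_cZ_{c'}>0$. Thus $Z_c$ keeps its sign along the curve. However, the vectors $x_c^2$ point to the left of a simple closed curve, so they turn by $\pm2\pi$. Hence $x_c$ and $Z_c$ return with the opposite sign, a contradiction.

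Pick a generic $s'\in(s-4\epsilon,s-3\epsilon)$. The edge $e$ is crossed at most once at this level. So the level set in $D$ is a single closed curve, with $e^\bullet$ inside and $e^\circ$ outside. Its exterior $O=\{H[Z]<s'\}\cap\overline D$ is connected, and contains $\partial D$ and $e^\circ$. The function $\Psi=H[Z]-H[X]$ satisfies $\Psi<s-2\epsilon$ on $O$, while $\Psi(0)>s-\epsilon$.

\textbf{Step 3: there are no saddles.} Add a small generic constant to $X$, and put $U=Z-X$. We claim that $N_U(v)=1$ at each vertex $v\in D$ with $v\ne e^\bullet$ and $\Psi(v)>s-\epsilon$.

Suppose that $N_U(v)\ge3$. Each quad where $U$ changes sign at $v$ contains both a higher and a lower neighbour of $v$ in $\cT$. So $\Psi-\Psi(v)$ has signs $+,-,+,-$ at four neighbours $v_1,\dots,v_4$, in cyclic order.

The components of $\{\Psi>\Psi(v)\}$ containing $v_1$ and $v_3$ avoid $O$. By Lemma~\ref{lem:comp}, both contain $e^\bullet$. This gives a closed curve through $v$ in $\{\Psi\ge\Psi(v)\}$ that separates $v_2$ from $v_4$. By the same lemma, the components of $\{\Psi<\Psi(v)\}$ containing $v_2$ and $v_4$ contain $e^\circ$ or meet $\partial D$. So both contain $O$, a contradiction.

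\textbf{Step 4.} The unperturbed $U$ vanishes on a quad containing $0$. Let $\mathcal Z$ be the connected component at $0$ of the union of closed quads on which $U=0$. On $\mathcal Z$ we have $\Psi=\Psi(0)$, so $\mathcal Z$ avoids $O$. By Step 3 and Lemma~\ref{lem:sign}(ii), every vertex of $\mathcal Z$ other than $e^\bullet$ is interior to $\mathcal Z$. This is impossible for a non-empty finite union of quads.
\end{proof}

\subsection{A Beurling estimate}
\begin{lemma}\label{lem:barrier}
Let $r\ge C\delta$, and let $\gamma\subset\partial B(y,r)$ be an arc of length $r/10$. For each choice of sign, there is an $s$-holomorphic function $Z$ on $\overline B(y,r)$ such that $b=\pm H[Z]+\mathrm{const}$ satisfies
\[
b(y)=1,\qquad b\le0\ \text{ on }\partial B(y,r)\setminus\gamma,\qquad b\le C\ \text{ on }\overline B(y,r).
\]
\end{lemma}
\begin{proof}
We argue by compactness, with $y=0$, $r=1$, $\gamma$ fixed and $\delta\to0$. By Proposition~\ref{prop:limit}, it suffices to treat each limit $\vartheta$. We need a finite sum $f$ of functions $K_\vartheta(\cdot,a)\rho$, $|a|>3$, such that $\pm(H[f](0)-H[f])>1$ on the closed arc complementary to $\gamma$.

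Let $E$ be the union of this arc and a radius ending on it. A continuous function on $E$ with the required property exists. Take it to vanish on the arc and to be a real multiple of $p$ on the radius, where $p^2$ is parallel to the radius and oriented according to the sign. So it is enough to show that the sums above are dense in $C(E;\R^2)$. We follow the proof of the Hartogs--Rosenthal theorem.

Let a vector measure $\nu$ on $E$ annihilate them. By antisymmetry, $\hat\nu(a)=\int K_\vartheta(y,a)^\top d\nu(y)$ is $\vartheta$-holomorphic on the connected set $\C\setminus E$. It vanishes for $|a|>3$, hence on $\C\setminus E$ by Lemma~\ref{lem:qr}, hence almost everywhere.

Let $\varphi$ be a smooth compactly supported vector field. Stokes' formula for the form $\varphi\cdot dM\,K_\vartheta(\cdot,y)\rho$ gives $\varphi(y)=\int K_\vartheta(y,a)\psi(a)\,d^2a$, with $\psi$ bounded and compactly supported. Thus $\int\varphi\cdot d\nu=\int\psi\cdot\hat\nu\,d^2a=0$, and $\nu=0$.
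\end{proof}

From now on, $d(y)$ is the distance from $y$ to the boundary of the domain.

\begin{proposition}\label{prop:beurling}
Let $\Omega$ be a discrete domain, $y\in\Omega$, and $y_*$ a nearest boundary point. For $r>d(y)$, let $D_r$ be the component of $\Omega\cap B(y_*,r)$ containing $y$. Suppose that $F$ is $s$-holomorphic on the quads meeting $D_R$, that it is wired at their black boundary vertices, and that $H[F]=0$ at their white boundary vertices. Then
\[
|H[F](y)|\le C\Big(\frac{d(y)+\delta}{R}\Big)^{\beta}\sup_{D_R}|H[F]|.
\]
The same holds for free boundary conditions, with the colours exchanged.
\end{proposition}
\begin{proof}
Let $r\ge C(d(y)+\delta)$ and $4r\le R$, and suppose that $|H[F]|\le1$ on $D_{4r}$. It suffices to find $\eta=\eta(\kappa)>0$ such that $|H[F]|\le1-\eta$ at the points $y_0\in\overline{D_r}$ with $|y_0-y_*|=r$. The claim then follows from the maximum principle and iteration.

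Suppose that $1\mp H[F](y_0)\le\eta$. Take a barrier $b=\mp H[Z]+\mathrm{const}$ in $B(y_0,r/100)$, with any arc $\gamma$. Consider
\[
\varphi=1\mp H[F]-2\eta b=\mathrm{const}\mp\big(H[F]-H[\sqrt{2\eta}\,Z]\big).
\]
We have $\varphi(y_0)<0$. On the component of $\{\varphi<0\}$ containing $y_0$, we have $1\mp H[F]\le C\eta<1$. For the upper sign, this component contains no white boundary vertex. For the lower sign it contains no boundary point, since $H[F]\ge0$ on the boundary.

By Lemma~\ref{lem:comp}, the component reaches the circle $\partial B(y_0,r/100)$. It can do so only on $\gamma$. So there is a path in $\Omega$ from $y_0$ to $\gamma$ along which $1\mp H[F]\le C\eta$.

Repeat this from the endpoint, with $C\eta$ in place of $\eta$. By choosing the successive arcs, we steer the path around $y_*$ within the annulus $r/2<|\cdot-y_*|<2r$ until it crosses itself. The number of steps is bounded, so this is possible if $\eta$ is small. We obtain a loop in $\Omega$ around $y_*\notin\Omega$, contradicting simple connectivity.
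\end{proof}

\section{Proofs of the convergence statements}

\subsection{Proofs in the full plane}
The difference $R_\Omega(\cdot,w)=K_\Omega(\cdot,w)-K(\cdot,w)$ has no pole.

\begin{proposition}\label{prop:apriori}
Let $d=d(w)\ge C\delta$ and $|\rho|=1$. Then $|H[K_\Omega(\cdot,w)\rho]|\le C/d$ outside $B(w,d/4)$, and $\|R_\Omega(\cdot,w)\|\le C/d$ in $B(w,d/2)$.
\end{proposition}
\begin{proof}
The second bound follows from the first, Theorem~\ref{thm:reg} and \eqref{eq:max}. Suppose that the first fails. Scale so that $w=0$ and $d=1$. We obtain a sequence with $\delta\to0$ along which the maximum $A$ of $|H[K_\Omega(\cdot,w)\rho]|$ outside $B(0,1/4)$ tends to infinity. By Lemma~\ref{lem:comp}, this maximum is attained on $\partial B(0,1/4)$.

By Theorem~\ref{thm:reg} and \eqref{eq:max}, $A^{-1/2}R_\Omega(\cdot,w)\rho$ is locally bounded in $B(0,1)$. Let $f$ be a subsequential limit. It is also the limit of $A^{-1/2}K_\Omega(\cdot,w)\rho$ away from $0$. So $|H[f]|$ attains the value $1$ on $\partial B(0,1/4)$, and is at most $1$ outside $B(0,1/4)$. By Lemma~\ref{lem:qr}, $H[f]\equiv\pm1$. This contradicts Proposition~\ref{prop:beurling} near the boundary point closest to $w$.
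\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Fix $\cS^\delta$ and let $\Omega$ increase to $\C$. By Proposition~\ref{prop:apriori}, $R_\Omega\to0$. So \eqref{eq:KC} holds in infinite volume, with $K$ in place of $K_\Omega$. Proposition~\ref{prop:limit} then gives \eqref{eq:ferm}.

Let $c,c'$ be the two corners of a quad $z$ at a black vertex $v$. Then $\chi_c\chi_{c'}=\pm\varepsilon_z$. Also $v-z=x_cx_{c'}\cos\theta_z$ and $r_z=|v-z|\sin\phi_{v,z}$, so
\begin{equation}\label{eq:wedge}
|\det(x_c,x_{c'})|=r_z/\cos\theta_z.
\end{equation}
By the Pfaffian formula, $\Cov(\varepsilon_{z_1},\varepsilon_{z_2})$ is, up to sign, the determinant of the $2\times2$ matrix of fermionic correlations between these pairs of corners. It is non-negative by Griffiths' inequality. Hence, exactly,
\begin{equation}\label{eq:exact}
\Cov(\varepsilon_{z_1},\varepsilon_{z_2})=\frac{4\,r_{z_1}r_{z_2}}{\cos\theta_{z_1}\cos\theta_{z_2}}\,|\det K(z_1,z_2)|.
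\end{equation}
This proves \eqref{eq:cov}.
\end{proof}

\subsection{Proofs in bounded domains}
Let $\varphi_0$ be a conformal map of the domain onto the unit disc with $\varphi_0(y_0)=0$. For a set $E$ of prime ends, define
\[
\omega_E(y,y_0)=\Big(\frac{d(y)}{d(y_0)\,\dist(\varphi_0(y),\varphi_0(E))^2}\Big)^{\beta}.
\]
By the classical estimates of Beurling and Koebe, every path $\gamma$ in the domain satisfies $\diam\varphi_0(\gamma)\le C(\diam\gamma/d(y_0))^{1/2}$. This bounds from below the diameter of a path joining $y$ to $E$.

Theorem~\ref{thm:reg} shows that FK observables are precompact. By Proposition~\ref{prop:beurling} and the previous bound, any subsequential limit $f$, with $h=H[f]\in[0,1]$, satisfies
\begin{equation}\label{eq:FKbounds}
|f|\le Cd^{-1/2},\qquad h(y)\le C\omega_J(y,y_0),\qquad1-h(y)\le C\omega_{\partial\Omega\setminus J}(y,y_0)
\end{equation}
for all $y,y_0\in\Omega$. If $h_1,h_2$ both satisfy \eqref{eq:FKbounds}, then $\min(h_1,1-h_2)\le C\omega_E$, where $E$ consists of the two ends of $J$.

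\begin{lemma}\label{lem:PL}
Let $f,g$ be $\vartheta$-holomorphic in $\Omega$ and of order $O(d^{-1/2})$, and let $\Psi=H[f,g]$. Suppose that $\Psi(y)\le A\,\omega_E(y,y_0)$ for all $y,y_0$, where $A$ is a constant and $E$ is finite. Then $\Psi\le0$.
\end{lemma}
\begin{proof}
Taking $y=y_0$ gives $\Psi\le A$. Suppose that $\Psi(y_n)\to\sup\Psi>0$. Translate $y_n$ to $0$, dilate so that $d(y_n)=1$, and multiply $f,g$ by the square root of the original $d(y_n)$. Along a subsequence, the following converge: the inverse Riemann maps, to a univalent function $\psi$; the images of $E$ on the unit circle; and the rescaled $\vartheta$, $f$, $g$, $\Psi$.

The limit of $\Psi$ has a maximum at $0$. By Lemma~\ref{lem:qr}, it is a positive constant. Choose a point $\xi$ of the unit circle, outside the limit of $E$, at which $\psi$ has a finite radial limit. The hypothesis with $y_0=y_n$ shows that this constant is arbitrarily small at $\psi(r\xi)$ as $r\uparrow1$. This is a contradiction.
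\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
Let $f_1,f_2$ satisfy \eqref{eq:FKbounds}. Then
\[
h_1-h_2=H[f_1-f_2,f_1+f_2]\le\min(h_1,1-h_2).
\]
By Lemma~\ref{lem:PL} and symmetry, $h_1=h_2$. By Lemma~\ref{lem:qr}, $f_1=\pm f_2$. This proves convergence to a function $f_J$, and \eqref{eq:FKbounds} gives the boundary values of $h_J$.

Let $h$ be any other solution of the boundary value problem. Take arcs $J''\Subset J\Subset J'$. Lemma~\ref{lem:qr} gives $h_{J''}\le h\le h_{J'}$. As $J',J''\to J$, all subsequential limits of both bounds satisfy \eqref{eq:FKbounds} for $J$. Hence $h=h_J$.
\end{proof}

For wired boundary conditions we need a combinatorial fact. Let $X=K_\Omega(\cdot,w)\rho$. List its values along $\partial\Omega$, continuing the sign of $x_c$ through the fans, and insert a factor $-1$ at each black vertex. Call the result the \emph{boundary sequence} of $X$.

\begin{lemma}\label{lem:count}
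Ignoring zeros, the boundary sequence changes sign at most three times.
\end{lemma}
\begin{proof}
Let $Y$ be the FK observable whose free arc is a single black vertex $v_0$. Replace $X$ by $X+\epsilon Y+\epsilon^2p$, with $p$ generic and $\epsilon$ small. No corner value now vanishes. There is a sign change at every inner vertex, and at every black boundary vertex except possibly $v_0$.

If $\Omega$ has $n$ quads, Euler's formula shows that there are exactly $n$ such vertices. Each quad carries one sign change, except $w$, which carries at most three. So at most two sign changes occur at white boundary vertices, and the sequence may also change sign at $v_0$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wired}]
\textbf{Step 1: reduction to uniqueness.} The primitive of two wired functions has no period along the boundary. So $R_{\Omega^\delta}(z,w)=-R_{\Omega^\delta}(w,z)^\top$ for $z\ne w$. This also holds for $z=w$. Indeed, $x_c\cdot R_{\Omega^\delta}(w,w)x_c=0$ for each corner $c$ of $w$, because the two correlations have the same value $\pm1$ at $c$. By \eqref{eq:wedge} and Griffiths' inequality, the left side of \eqref{eq:density} therefore equals $2\|R_{\Omega^\delta}(z,z)\|$. Formula \eqref{eq:exact} also holds in $\Omega^\delta$.

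By Proposition~\ref{prop:apriori} and Theorem~\ref{thm:reg}, the kernels $R_{\Omega^\delta}$ are precompact on $\Omega\times\Omega$. Limits of $K_{\Omega^\delta}(\cdot,w)$ are $O(d^{-1/2})$ near the boundary. Let $K_1,K_2$ be two subsequential limits, possibly for different sequences of lattices with the same $\Omega$ and $\vartheta$. The difference $\Delta=K_1-K_2$ is antisymmetric and $\vartheta$-holomorphic in each variable. It remains to show that $\Delta=0$.

Fix a countable dense family of boundary arcs. Let $a$ avoid the countably many zeros of the corresponding functions $f_J$, and let $w\to a$. Apply Lemma~\ref{lem:count} to the residues $1$ and $i$, on both sequences. After extraction, the sign changes accumulate only at finitely many prime ends. Let $J$ be a closed arc of the family that avoids them.

\textbf{Step 2: pairing with the FK observable.} Let $Y$ be the FK observable with free arc $J^\delta\to J$. Consider $X=K_{\Omega^\delta}(\cdot,w)\rho$ with $\rho\in\{1,i\}$. The function $H[X,Y]$ is constant on the white vertices of the wired arc.

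Now follow the remaining part of the boundary, marked corners included. At a black vertex, $X$ flips its sign and $Y$ keeps it, by Lemma~\ref{lem:FK}(i). At a white vertex, $Y$ flips its sign and $X$ weakly keeps it, by the choice of $J$. By \eqref{eq:incr}, $H[X,Y]$ is monotone along this part. Its variation therefore equals the modulus $|\rho\cdot Y(w)|$ of its period.

Take instead a unit vector $\rho$ orthogonal to $Y(w)$. Then $\Phi=H[X,Y]$ is single-valued. Normalize it to vanish at the frozen white vertices. By linearity, $|\Phi|\le\lambda:=2|Y(w)|$ at the frozen black vertices.

Fix a small disc $B$ around $a$. On $\partial B$, the function $H[Y]$ stays away from $0$ and $1$. Apply Lemma~\ref{lem:FK}(ii) to $\pm X$ minus multiples of $Y$. Outside $B$ we obtain
\[
|\Phi|\le\lambda H[Y]+A_J\,\big(\max\nolimits_{\partial B}|\Phi|\big)\min(H[Y],1-H[Y]),
\]
with $A_J$ independent of $\delta$.

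The maximum on $\partial B$ stays bounded. Otherwise, since $\nabla\Phi$ is locally bounded away from $a$, the function $\Phi/\max_{\partial B}|\Phi|$ would converge to $\pm1$ along a subsequence. This contradicts the last inequality where $h_J$ is small.

Let $\delta\to0$ along both sequences and subtract. Let $\rho_J$ be a unit vector orthogonal to $f_J(a)$, and put $g_J=\Delta(\cdot,a)\rho_J$. We obtain, on all of $\Omega$ after enlarging the constant,
\[
\pm H[g_J,f_J]-4|f_J(a)|\,h_J\le A'_J\min(h_J,1-h_J).
\]
The left side is a primitive of the kind considered in Lemma~\ref{lem:PL}. Therefore
\begin{equation}\label{eq:key}
|H[g_J,f_J]|\le4|f_J(a)|\,h_J.
\end{equation}

\textbf{Step 3: shrinking the free arc.} Let $J$ shrink to a prime end outside the exceptional set, with $\rho_J\to\rho$. By \eqref{eq:FKbounds} and Lemma~\ref{lem:PL}, $h_J\to0$ locally uniformly. We claim that $\Delta(\cdot,a)\rho\equiv0$.

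If not, the functions $g_J$ are equicontinuous and bounded away from $0$ on some closed annulus $\mathcal A$ around $a$. Let $y_J$ maximize $|f_J(y)|\dist(y,\partial\mathcal A)$ over $\mathcal A$. Denote the maximum by $N_J$, and put $r_J=\dist(y_J,\partial\mathcal A)$.

On $B(y_J,r_J/2)$ we have $|f_J|\le2|f_J(y_J)|$. By the H\"older estimate for quasiregular maps, $f_J$ and $g_J$ have small relative oscillation on a concentric disc of radius comparable to $r_J$. Hence $N_J\le A\osc_{\mathcal A}H[g_J,f_J]$, with $A$ independent of $J$. The maximum principle for $|f_J|$ gives $|f_J(a)|\le AN_J$. Since $f_J(a)\ne0$, \eqref{eq:key} yields $1\le8A^2\sup_{\mathcal A}h_J$. This is a contradiction.

\textbf{Step 4: conclusion.} We have shown that the vectors $\Delta(y,a)^\top\xi$, for $y\in\Omega$ and $\xi\in\R^2$, are all parallel. This holds for a dense set of $a$, hence for all $a$.

Two $\vartheta$-holomorphic functions that are pointwise parallel are proportional. Indeed, their ratio is locally a continuous real function, so one of its level sets is not discrete, and Lemma~\ref{lem:qr} applies. Thus $\Delta(y,a)=f(y)g(a)^\top$ for some functions $f,g$. If $\Delta\not\equiv0$, antisymmetry gives $f=\tau g$ with $\tau=-\tau$, which is absurd.
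\end{proof}

\subsection{Crossing estimates}
\begin{proof}[Proof of Theorem~\ref{thm:rsw}]
Consider a discrete domain with four boundary arcs $W_1,J_1,W_2,J_2$, alternately wired and free. The arcs $W_1,W_2$ carry two distinct spins. Put $s=\E[\sigma_{W_1}\sigma_{W_2}]$. We first show that $s$ stays bounded from below when $\delta\to0$ and the marked domains converge to a non-degenerate rectangle.

The arcs $J_1,J_2$ form a single disorder vertex $J$. The observable $X_c=\E[\chi_c\mu_J\sigma_{W_1}]$ is $s$-holomorphic, wired along $W_1,W_2$, and free along $J_1,J_2$. It equals $\pm1$ at the marked corners next to $W_1$, and $\pm s$ at those next to $W_2$. So $H[X]$ has boundary values $0,1,1-s^2,1$, and $0\le H[X]\le1$. As in Lemma~\ref{lem:FK}(i), $X$ does not change sign at the white vertices of $W_1$.

Let $Y$ be the FK observable with wired arc $W_2$. The function $H[X,Y]$ is constant on the frozen vertices of each of $J_1$, $W_2$ and $J_2$. It changes by $\pm s$ along each marked corner next to $W_2$. As in Step 2 above, it is monotone along $W_1$ and the two adjacent marked corners. By Lemma~\ref{lem:FK}(ii),
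\[
\osc H[X,Y]\le2s.
\]
By Theorem~\ref{thm:reg}, $X$ and $Y$ have subsequential limits $f$ and $g$. Proposition~\ref{prop:beurling} shows that $H[f]$ and $H[g]$ come arbitrarily close to both $0$ and $1$. So $f,g\not\equiv0$, and $H[f,g]$ is not constant by Lemma~\ref{lem:qr}. Hence $\liminf s>0$.

By compactness, $s\ge s_0>0$ in every discretized rectangle of width at least $L\delta$. Here $s_0$ and $L$ depend only on $\kappa$ and a bound on the aspect ratio. The same holds for the dual model. By the Edwards--Sokal coupling, $s$ is the probability of an open crossing from $W_1$ to $W_2$.

The rest is the standard argument of \cite[Proposition~2.10]{DGP} and \cite[Section~5.6]{Che20}. Take a long rectangle with wired short sides and free long sides. Its middle part is crossed lengthwise with probability at least $s_0$. Condition on the configuration in the middle. By monotonicity in boundary conditions, each end part contains a dual crossing between the long sides with probability at least $s_0$.

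These two dual crossings screen the wired sides. So the middle part is crossed with probability at least $s_0^3$ under free boundary conditions. The FKG inequality, applied to a bounded number of such rectangles in the annulus, produces the circuit.
\end{proof}

\end{document}
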